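\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\ve{\vert\vert\vert}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Convergence schemes and the fixed point property]{Convergence schemes and the fixed point property: renormings of $L_1$ and of separable dual spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Fixed point property, nonexpansive mappings, renorming, projection schemes, von Neumann algebras, Musielak--Orlicz spaces, James space}
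\subjclass[2020]{47H09, 47H10, 46B03, 46E30, 46L52}

\begin{abstract}
Dom\'{\i}nguez Benavides, Jap\'on and Lin recently proved the fixed point property (FPP) for Banach spaces with a suitable projection scheme $\cP$ satisfying $\Delta(\cP)<1/(1+2K(\cP))$. We obtain a criterion that requires neither projections nor an asymptotic $\ell_1$ structure. For projection schemes it gives their theorem under the optimal condition $\Delta(\cP)<1$.

We deduce that $L_1[0,1]$ has an equivalent norm with the FPP. More generally, the predual of a von Neumann algebra has such a norm if and only if the algebra is $\sigma$-finite. We also characterize the FPP in a large class of Musielak--Orlicz spaces; for instance, $L\log L$ has it for the Luxemburg norm. A companion criterion shows that every separable dual space can be renormed to have the FPP. Hence there are nonreflexive spaces with the FPP that contain no copy of $\ell_1$.
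\end{abstract}

\maketitle

\section{Introduction}

A mapping $T$ is nonexpansive if $\|Tx-Ty\|\le\|x-y\|$ on its domain. A Banach space has the fixed point property (FPP) when none of its nonempty closed bounded convex subsets admits a nonexpansive self-mapping without fixed points. Restricting the domains to weakly compact convex sets gives the weak fixed point property (w-FPP).

Dom\'{\i}nguez Benavides \cite{DB} showed that every reflexive space has an equivalent norm with the FPP. According to a recent preprint of OpenAI \cite{OAI}, no renorming is needed. That method has since given the w-FPP for spaces with the Radon--Nikod\'ym property and for spaces isomorphic to $c_0$; see \cite{Bar} and the note of Tanaka cited there. These results concern weakly compact domains, and we do not use them.

The first nonreflexive space with the FPP was Lin's renorming of $\ell_1$ \cite{Lin1}, whose proof was extended in \cite{CS,HJ1,HJL,Lin2}. Hern\'andez-Linares and Jap\'on \cite{HJ1} renormed the subspaces of $L_1$ whose unit ball is relatively compact in measure. For $L_1[0,1]$ itself, and for preduals of finite von Neumann algebras, they obtained a norm for which \emph{affine} nonexpansive mappings have fixed points \cite{HJ2}. The most general criterion we know is that of Dom\'{\i}nguez Benavides, Jap\'on and Lin \cite{DJL}, recalled as Theorem \ref{DJL} below, which they used to settle the case of variable Lebesgue spaces. To our knowledge, two questions have remained open. Can $L_1[0,1]$ be renormed to have the FPP? Must a nonreflexive space with the FPP contain $\ell_1$?

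Our aim is to improve the criterion of \cite{DJL} and to answer both questions. We replace the projections by a linear space of sequences that are declared to be null, which we call a convergence scheme.

\medskip

Section 2 fixes the notation. Section 3 introduces convergence schemes and two metric conditions attached to them. In Section 4 we prove a selection principle of Baire type for approximate fixed point sequences. It allows us to keep their limits in a small ball, and it replaces the estimates responsible for the constant $1+2K(\cP)$ in \cite{DJL}.

Section 5 contains the main result, Theorem \ref{main}. For projection schemes it raises the admissible bound for $\Delta(\cP)$ from $1/(1+2K(\cP))\le 1/3$ to $1$, which is best possible (Corollary \ref{sharp}). We also prove a second criterion, Theorem \ref{second}, for schemes in which every bounded sequence has a convergent subsequence.

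In Section 6 we apply Theorem \ref{main} to modular norms. A Musielak--Orlicz space generated by a doubling function which is strictly convex off the atoms has the FPP exactly when it contains no asymptotically isometric copy of $\ell_1$ (Theorem \ref{MO}). The predual of a von Neumann algebra can be renormed to have the FPP exactly when the algebra is $\sigma$-finite (Theorem \ref{vN}). Each of these theorems answers the first question affirmatively.

In Section 7 we show that every separable dual space has an equivalent norm with the FPP (Theorem \ref{dual}). Applied to the James space, this answers the second question negatively. The last section gives explicit examples.

\section{Preliminaries: invariant sets and projection schemes}

Scalars are real, and complex spaces are regarded as real ones. Boldface letters denote bounded sequences, $\bx=(x_n)$, and a vector is identified with the corresponding constant sequence. We write
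$$
r(\bx)=\limsup_n\|x_n\|,\qquad r_{\bx}(z)=\limsup_n\|x_n-z\|,
$$
$$
D(\bx,\by)=\limsup_m\limsup_n\|x_n-y_m\|,\qquad D(\bx)=D(\bx,\bx).
$$
Note that $D(\bx)=0$ if and only if $\bx$ converges in norm.

\subsection{Invariant sets}

Let $C$ be nonempty, closed, bounded and convex, and let $T:C\to C$ be nonexpansive. By an \emph{invariant set} we mean a nonempty closed convex $E\subset C$ with $T(E)\subset E$. A sequence $\bx$ in $C$ with $\|Tx_n-x_n\|\to0$ is an approximate fixed point sequence (a.f.p.s.). We use three standard facts.

\begin{itemize}
\item[(F1)] Every invariant set $E$ contains an a.f.p.s. Indeed, given $z\in E$, the contraction principle provides $y_m\in E$ with
\begin{equation}\label{res}
y_m=\tfrac1m z+\left(1-\tfrac1m\right)Ty_m .
\end{equation}
\item[(F2)] If $\bx$ is an a.f.p.s., the continuous convex function $r_\bx$ satisfies $r_\bx(Tz)\le r_\bx(z)$. So if $E$ is invariant, $\{z\in E:r_\bx(z)\le c\}$ is invariant or empty.
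\item[(F3)] The smallest invariant set containing a given point is separable.
\end{itemize}

A space contains an \emph{asymptotically isometric copy of $\ell_1$} if there are vectors $v_k$ and numbers $\epsilon_k\to0$ in $(0,1)$ such that
$\sum(1-\epsilon_k)|t_k|\le\|\sum t_kv_k\|\le\sum|t_k|$ for all $(t_k)\in\ell_1$. Such a space fails the FPP \cite{DL}.

\subsection{Projection schemes}

The following notions are from \cite{DJL}. A \emph{projection scheme} on $X$ is a family $\cP=\{P_n:1\le n\le\omega\}$ of bounded linear projections such that $P_nP_m=P_{\min\{n,m\}}$, $P_nx\to P_\omega x$ for all $x$, and $I-P_\omega$ has finite rank. Put $K(\cP)=\sup_n\|P_n\|$.

The scheme is \emph{premonotone} if $\|I-P_n\|\le1$ for $n\in\mathbb N$. It is \emph{boundedly complete} if every bounded sequence with $P_nw_m=w_n$ for $n\le m$ has the form $w_n=P_nw$ with $w\in P_\omega(X)$. The space is \emph{$\cP$-AUC} if each $P_n$, $n\in\mathbb N$, is a sum $A_n+B_n$ of bounded projections, where $B_n$ has finite rank and $\|A_n(a_k-b_k)\|\to_k0$ whenever $a_k,b_k\in B_X$ and $\|a_k+b_k\|\to2$.

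A sequence $\bu$ is \emph{$\cP$-null} if $(I-P_\omega)u_n\to0$ and $P_ku_n\to0$ for each $k\in\mathbb N$. With $\bu$ ranging over the $\cP$-null sequences with $r(\bu)=1$, set
\begin{align*}
S(P_k)&=\inf\{r(\bu+x):\|x\|=1,\ P_kx=0\},\\
\Delta_{P_k}(\lambda)&=\sup\{r(\bu+\lambda x)-1:\|x\|=1,\ P_kx=x\},\\
\Delta(\cP)&=\sup_k\,\limsup_{\lambda\to0^+}\Delta_{P_k}(\lambda)/\lambda .
\end{align*}
The space is of \emph{$\cP$-asymptotically $\ell_1$-type} if $S(P_k)\to2$. Conditions on these quantities are void if there is no such $\bu$. One always has $\Delta(\cP)\le1$.

\begin{theorem}[{\cite[Theorem 5.4]{DJL}}]\label{DJL}
Let $\cP$ be a premonotone boundedly complete projection scheme on $X$. If $X$ is $\cP$-AUC and of $\cP$-asymptotically $\ell_1$-type, and $\Delta(\cP)<1/(1+2K(\cP))$, then $X$ has the FPP.
\end{theorem}

\section{Convergence schemes: definition and first properties}

\begin{definition}
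Let $\cN$ be a linear space of bounded sequences in $X$ which contains the norm-null sequences and is stable under passing to subsequences. We say that $\bx$ is \emph{$\cN$-convergent} to $x$ if $\bx-x\in\cN$. We call $\cN$ a \emph{convergence scheme} if, for each separable $Y\subset X$, the $\cN$-limits of sequences in $Y$ form a separable set.
\end{definition}

\begin{example}\label{NP}
The bounded $\cP$-null sequences of a projection scheme form a convergence scheme $\cN_\cP$. Indeed, if $x$ is the limit of a sequence in $Y$, then $P_kx\in\overline{P_k(Y)}$ for all $k$, and $x=\lim_kP_kx+(I-P_\omega)x$.
\end{example}

Our first condition takes the place of both premonotonicity and the $\ell_1$-type assumption.

\begin{definition}
The space $X$ is \emph{$\cN$-separating} if
$$
D(\bx,\by)\ge\min\{D(\bx),D(\by)\}
$$
for all $\cN$-convergent sequences $\bx$ and $\by$.
\end{definition}

The next inequality is contained in \cite[Lemma 5.3]{DJL}. We include the short proof.

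\begin{lemma}\label{Psep}
Let $\cP$ be premonotone and let $X$ be of $\cP$-asymptotically $\ell_1$-type. If $\bx=x+\bu$ and $\by=y+\bv$ with $\bu,\bv\in\cN_\cP$, then $D(\bx,\by)\ge r(\bu)+r(\bv)$. In particular $D(\bx)=2r(\bu)$, and $X$ is $\cN_\cP$-separating.
\end{lemma}

\begin{proof}
We may assume that some member of $\cN_\cP$ is not norm-null. Take $k$ with $s_k:=S(P_k)-1>0$. Let $\bw\in\cN_\cP$ and $P_kh=0$, and put $a=r(\bw)$, $b=\|h\|$, $c=\max\{a,b\}$. If $ab>0$, then
$$
r(\bw+h)\ge c\,r(\bw/a+h/b)-(c-a)-(c-b)\ge s_k(a+b),
$$
and the resulting inequality is trivial if $ab=0$. Let $Q=I-P_k$. Since $\|Q\|\le1$ and $Qu_n-u_n\to0$,
$$
r_\bx(y_m)\ge r(\bu+Q(x-y_m))\ge s_k\big(r(\bu)+\|Q(y_m-x)\|\big).
$$
Moreover $\limsup_m\|Q(y_m-x)\|=r(\bv+Q(y-x))\ge s_kr(\bv)$. Now let $k\to\infty$.
\end{proof}

Our second condition involves the rate at which $D(\bu,\bu)$ changes when the second copy of $\bu$ moves towards a point $h$.

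\begin{definition}
Let $\cN_1=\{\bu\in\cN:D(\bu)=1\}$. For $h\in X$ define
$$
\theta(h)=\inf_{0<\lambda\le1}\ \sup_{\bu\in\cN_1}\frac{D(\bu,(1-\lambda)\bu+\lambda h)-1}{\lambda}\in[-\infty,\infty].
$$
\end{definition}

By the triangle inequality, $\theta(h)\le\theta(h')+\|h-h'\|$.

\begin{lemma}\label{Ptheta}
Under the assumptions of Lemma \ref{Psep}, suppose that $\Delta(\cP)\le s$ with $s\ge0$, and let $\cN=\cN_\cP$. Then $\limsup_n\theta(u_n)\le(s-1)/2$ for every $\bu\in\cN_1$.
\end{lemma}

\begin{proof}
Every member of $\cN_1$ has $r=1/2$, by Lemma \ref{Psep}. Let $h=P_kh$, let $\lambda>0$ be small, and put $t=1-\lambda/2$. Given $\bv\in\cN_1$, choose increasing sequences $(n_j)$, $(m_j)$ such that $w_j=v_{n_j}-(1-\lambda)v_{m_j}$ satisfies
$$
r(\bw-\lambda h)=D(\bv,(1-\lambda)\bv+\lambda h).
$$
Then $\bw\in\cN$ and $r(\bw)\le t$. If $r(\bw)>0$, then $\bw$ is a convex combination of $0$ and $t\bw/r(\bw)$. Hence, in all cases,
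$$
r(\bw-\lambda h)\le\max\big\{\lambda\|h\|,\ t+t\Delta_{P_k}(\lambda\|h\|/t)\big\}.
$$
This bound does not depend on $\bv$, and its second term is the larger one for small $\lambda$. Letting $\lambda\to0$ gives $\theta(h)\le s\|h\|-1/2$. By density, this holds for all $h\in P_\omega(X)$. Finally, if $\bu\in\cN_1$, then $u_n-P_\omega u_n\to0$ and $r(\bu)=1/2$.
\end{proof}

\section{$\cN$-rotundity and the selection of approximate fixed point sequences}

In \cite[Section 4]{DJL}, convergent a.f.p.s.\ are found inside approximate asymptotic centers. We follow that idea, using a variant of the full convexity of Fan and Glicksberg \cite{FG}.

\begin{definition}
The space $X$ is \emph{$\cN$-rotund} if a bounded sequence $\bz$ has an $\cN$-convergent subsequence whenever, for some bounded sequence $\bx$, the limit
\begin{equation}\label{R}
R=\lim_{i,j\to\infty}r_\bx\Big(\frac{z_i+z_j}2\Big)
\end{equation}
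exists. The case $i=j$ is included in this limit.
\end{definition}

If $R=0$, then $\bz$ converges in norm, because $\|z_i-z_j\|\le r_\bx(z_i)+r_\bx(z_j)$. So only the case $R>0$ needs to be checked.

\begin{lemma}\label{mid}
Suppose that \eqref{R} holds with $R>0$, and let $i_k,j_k\to\infty$. Then $z_{i_k}-z_{j_k}=R(a_k-b_k)$, where $\|a_k\|$, $\|b_k\|$ and $\|(a_k+b_k)/2\|$ tend to $1$.
\end{lemma}

\begin{proof}
Choose $n=n(k)$ such that $\|x_n-z\|\le r_\bx(z)+1/k$ for $z=z_{i_k}$ and $z=z_{j_k}$, while $\|x_n-z\|\ge r_\bx(z)-1/k$ for their midpoint $z$. Take $a_k=(z_{i_k}-x_n)/R$ and $b_k=(z_{j_k}-x_n)/R$.
\end{proof}

\begin{lemma}\label{Prot}
If $\cP$ is boundedly complete and $X$ is $\cP$-AUC, then $X$ is $\cN_\cP$-rotund.
\end{lemma}

\begin{proof}
Assume \eqref{R} with $R>0$. By Lemma \ref{mid}, $(A_nz_j)_j$ is Cauchy for every $n$. Since $B_n$ and $I-P_\omega$ have finite rank, along a subsequence we have $(I-P_\omega)z_j\to v$ and $P_nz_j\to w_n$ for every $n$. The sequence $(w_n)$ is bounded, and $P_nw_m=w_n$ for $n\le m$. Thus $w_n=P_nw$ with $w\in P_\omega(X)$, and the subsequence is $\cN_\cP$-convergent to $v+w$.
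\end{proof}

Given $T:C\to C$ as in Section 2, let $\mathcal A$ be the set of pairs $(\by,y)$ such that $\by$ is an a.f.p.s.\ in $C$ which is $\cN$-convergent to $y\in X$. We say that $(\by,y)$ \emph{lies in} $E$ if $y_n\in E$ for all large $n$. The limit $y$ need not belong to $E$.

\begin{theorem}\label{select}
Let $X$ be $\cN$-rotund and let $\mathcal A=\bigcup_{j\ge1}\cG_j$. Then there are an index $j$ and an invariant set $E$ such that, for every invariant set $E'\subset E$, some member of $\cG_j$ lies in $E'$.
\end{theorem}

\begin{proof}
Otherwise we can choose successively invariant sets $E_1\supset E_2\supset\cdots$ such that no member of $\cG_j$ lies in $E_j$. Fix an a.f.p.s.\ $\bx$ in $C$. The numbers $R_j=\inf_{E_j}r_\bx$ increase to a finite limit $R$. By (F1) and (F2), there are $z_j\in E_j$ with $r_\bx(z_j)\le R_j+1/j$ and $\|Tz_j-z_j\|\le1/j$. For $i\le j$, convexity gives
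$$
R_i\le r_\bx\Big(\frac{z_i+z_j}2\Big)\le R+\frac1i .
$$
Hence $\bz$ has an $\cN$-convergent subsequence. This gives a member of $\mathcal A$ that lies in every $E_j$. It therefore belongs to no $\cG_j$, which is absurd.
\end{proof}

\section{Fixed point criteria: main results}

The last step of the next proof goes back to Lin \cite{Lin1} and is also used in \cite{DJL}: an almost minimal a.f.p.s.\ is moved slightly towards a point chosen beforehand. Theorem \ref{select} lets us choose that point with no loss in the constants.

\begin{theorem}\label{main}
Let $\cN$ be a convergence scheme on a Banach space $X$. Assume that
\begin{enumerate}
\item $X$ is $\cN$-rotund,
\item $X$ is $\cN$-separating, and
\item $\liminf_n\theta(u_n)<0$ for every $\bu\in\cN_1$.
\end{enumerate}
Then $X$ has the FPP.
\end{theorem}

\begin{proof}
Suppose that $T:C\to C$ is nonexpansive and has no fixed point. By (F3) we may assume that $C$ is separable. Let $L$ be a countable dense subset of $\{y:(\by,y)\in\mathcal A\}$. If $(\by,y)\in\mathcal A$, then $D(\by)>0$, since the norm limit of an a.f.p.s.\ is a fixed point. Thus $(\by-y)/D(\by)\in\cN_1$.

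For $p\in L$ and positive rationals $d,\eta$, let $\cG(p,d,\eta)$ consist of the pairs $(\by,y)\in\mathcal A$ such that $D(\by)\ge d$,
$$
\liminf_n\theta\Big(\frac{y_n-y}{D(\by)}\Big)<-3\eta
\quad\text{and}\quad
\sup_{z\in C}\Big\|\frac{z-y}{D(\by)}-\frac{z-p}{d}\Big\|\le\eta .
$$
By (3) and the boundedness of $C$, these countably many classes cover $\mathcal A$. Let $\cG=\cG(p,d,\eta)$ and $E$ be given by Theorem \ref{select}, and let $\cG_E$ be the nonempty set of members of $\cG$ that lie in $E$.

Fix $(\bx,x)\in\cG_E$ and a term $z=x_N\in E$ such that $h=(z-x)/D(\bx)$ satisfies $\theta(h)<-3\eta$. There is $\lambda\in(0,1]$ such that
$$
D(\bu,(1-\lambda)\bu+\lambda h)\le1-3\eta\lambda\qquad\text{for all }\bu\in\cN_1 .
$$
For any $(\by,y)\in\cG_E$, the vector $h'=(z-y)/D(\by)$ satisfies $\|h'-h\|\le2\eta$. Taking $\bu=(\by-y)/D(\by)$, we obtain
\begin{equation}\label{gain}
D(\by,(1-\lambda)\by+\lambda z)=D(\by)\,D(\bu,(1-\lambda)\bu+\lambda h')\le(1-\eta\lambda)D(\by).
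\end{equation}

Let $\delta=\inf\{D(\by):(\by,y)\in\cG_E\}\ge d>0$. Choose $(\by,y)\in\cG_E$ and $c$ with $(1-\eta\lambda)D(\by)<c<\delta$. By \eqref{gain}, the set
$$
E'=\{w\in E:r_\by(w)\le c\}
$$
contains $(1-\lambda)y_m+\lambda z$ for large $m$, so it is invariant. Hence some $(\bw,w)\in\cG$ lies in $E'$, and in particular belongs to $\cG_E$. By (2),
$$
\delta\le\min\{D(\by),D(\bw)\}\le D(\by,\bw)\le c<\delta,
$$
a contradiction.
\end{proof}

\begin{corollary}\label{sharp}
Let $\cP$ be a premonotone boundedly complete projection scheme on $X$. If $X$ is $\cP$-AUC and of $\cP$-asymptotically $\ell_1$-type, and $\Delta(\cP)<1$, then $X$ has the FPP.
\end{corollary}

\begin{proof}
Lemmas \ref{Prot}, \ref{Psep} and \ref{Ptheta} give (1), (2) and (3) for $\cN_\cP$.
\end{proof}

The bound is optimal. The space $\ell_1$ with its basis projections satisfies all the other hypotheses, has $\Delta(\cP)=1$, and fails the FPP.

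\medskip

If bounded sequences have $\cN$-convergent subsequences, and every direction $h$ decreases $D$, then the separation condition can be omitted. We use the classical variational inequality for the points \eqref{res}, which underlies Reich's convergence theorem in uniformly smooth spaces \cite{Re}.

\begin{theorem}\label{second}
Let $\cN$ be a convergence scheme on $X$ for which every bounded sequence has an $\cN$-convergent subsequence. Suppose that for each $\bu\in\cN_1$ and $h\in X$ there is $\lambda\in(0,1]$ with $D(\bu,(1-\lambda)\bu+\lambda h)<1$. Then $X$ has the FPP.
\end{theorem}

\begin{proof}
Let $T:C\to C$ be nonexpansive, fix $z\in C$, and define $y_m$ by \eqref{res}. Then $z-y_m=(m-1)(y_m-Ty_m)$. For $\lambda\in(0,1]$ and $s=\lambda(m-1)$, this gives
$$
y_m=\frac1{1+s}\big((1-\lambda)y_m+\lambda z\big)+\frac s{1+s}Ty_m .
$$
By (F2), every a.f.p.s.\ $\bx$ therefore satisfies
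\begin{equation}\label{var}
r_\bx(y_m)\le r_\bx((1-\lambda)y_m+\lambda z).
\end{equation}
Let $\bx$ be a subsequence of $(y_m)$ which is $\cN$-convergent to some $x$. By \eqref{var}, $D(\bx)\le D(\bx,(1-\lambda)\bx+\lambda z)$ for all $\lambda\in(0,1]$. If $D(\bx)>0$, this contradicts the hypothesis for $\bu=(\bx-x)/D(\bx)$ and $h=(z-x)/D(\bx)$. So $\bx$ converges in norm, and its limit is a fixed point.
\end{proof}

\section{The FPP for modular norms and for preduals of von Neumann algebras}

\subsection{Modular norms}

Let $\rho:X\to[0,\infty)$ be an even convex function with $\rho(0)=0$ and $B_X=\{\rho\le1\}$. Let $g:X\to[0,\infty)$ satisfy $g(x_n)\to0$ whenever $\|x_n\|\to0$, and suppose that
$$
\cN=\{\bu\text{ bounded}:g(u_n)\to0\}
$$
is a linear space. We make two assumptions, the second of which is an identity of Brezis--Lieb type \cite{BL}.

\begin{itemize}
\item[(M1)] $\rho$ is bounded on bounded sets, and $\rho(x_n)\to0$ implies $\|x_n\|\to0$.
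\item[(M2)] $\rho(x+u_n)-\rho(u_n)\to\rho(x)$ for all $x\in X$ and $\bu\in\cN$.
\end{itemize}

By convexity and (M1), $\rho$ is Lipschitz on bounded sets and equals $1$ on the unit sphere. Also $\rho(x)\le\|x\|$ on $B_X$, and $\rho(x)\ge\|x\|$ outside $B_X$. In particular, the vectors in Lemma \ref{mid} satisfy
\begin{equation}\label{defect}
\rho(a_k)+\rho(b_k)-2\rho\Big(\frac{a_k+b_k}2\Big)\to0 .
\end{equation}
Put $\sigma(x)=\lim_{\lambda\to0^+}\rho(\lambda x)/\lambda$. This is a seminorm with $\sigma\le\rho$, and hence $\sigma\le\|\cdot\|$.

\begin{lemma}\label{modular}
Under (M1) and (M2), $\cN$ is a convergence scheme and $X$ is $\cN$-separating. Every $\bu\in\cN_1$ satisfies $\limsup_n\rho(u_n)=1/2$. If moreover $\liminf_n\sigma(u_n)<1/2$, then $\liminf_n\theta(u_n)<0$.
\end{lemma}

\begin{proof}
Suppose that the $\cN$-limits of sequences in some separable set form a nonseparable set. Then there are a bounded countable set $Y$ and a bounded, uncountable, uniformly separated set $L$ of $\cN$-limits of sequences in $Y$. By (M1), there is $\eta>0$ with $\rho(x-x')\ge2\eta$ for distinct $x,x'\in L$. Passing to an uncountable subset, we may assume that $|\rho(x)-\rho(x')|\le\eta$ on $L$.

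The sets $L_{y,k}=\{x\in L:g(y-x)<1/k\}$, for $y\in Y$ and $k\in\mathbb N$, form a countable family. So some $x\in L$ belongs to none of those that are countable. For each $k$, choose $y_k\in Y$ with $x\in L_{y_k,k}$, and then $x_k\in L_{y_k,k}\setminus\{x\}$. The sequence $x_k-x=(y_k-x)-(y_k-x_k)$ belongs to $\cN$. By (M2), $\rho(x_k)-\rho(x)-\rho(x_k-x)\to0$, which is impossible. Thus $\cN$ is a convergence scheme.

Let $\bx=x+\bu$ and $\by=y+\bv$ with $\bu,\bv\in\cN$. Using (M2) twice, we get for $\alpha>0$
\begin{equation}\label{split}
\begin{split}
&\limsup_m\limsup_n\rho\Big(\frac{x_n-y_m}\alpha\Big)\\
&\qquad=\limsup_n\rho\Big(\frac{u_n}\alpha\Big)+\limsup_m\rho\Big(\frac{v_m}\alpha\Big)+\rho\Big(\frac{x-y}\alpha\Big).
\end{split}
\end{equation}
If $\alpha>D(\bx,\by)$, the left side is at most $1$, so one of the first two terms on the right is at most $1/2$. Applying \eqref{split} to $(\bx,\bx)$ or to $(\by,\by)$ gives $\min\{D(\bx),D(\by)\}\le\alpha$. Hence $X$ is $\cN$-separating.

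If $\bx=\by=\bu\in\cN_1$ and $\alpha=1$, the left side of \eqref{split} equals $1$. So $\limsup_n\rho(u_n)=1/2$. It follows from \eqref{split} that, for all $\bv\in\cN_1$, $h\in X$ and $\lambda\in(0,1]$,
$$
\limsup_m\limsup_n\rho\big(v_n-(1-\lambda)v_m-\lambda h\big)\le1-\frac\lambda2+\rho(\lambda h).
$$
Let $\kappa$ be a Lipschitz constant of $\rho$ on $B_X$, so that $1-\rho(w)\le\kappa(1-\|w\|)$ for $w\in B_X$. Letting $\lambda\to0$, we conclude that $\theta(h)\le-(1/2-\sigma(h))/\kappa$ whenever $\sigma(h)<1/2$. This proves the last assertion.
\end{proof}

\subsection{Musielak--Orlicz spaces}

Let $(\Omega,\Sigma,\mu)$ be $\sigma$-finite. Let $\Phi:\Omega\times[0,\infty)\to[0,\infty)$ be measurable in the first variable and convex in the second, with $\Phi(t,s)=0$ exactly when $s=0$. We assume that $\Phi$ is \emph{doubling}: $\Phi(t,2s)\le K\Phi(t,s)$ for some constant $K$. The space $L^\Phi$ consists of the measurable functions with
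$$
\rho(x)=\int_\Omega\Phi(t,|x(t)|)\,d\mu<\infty,
$$
and carries the Luxemburg norm, whose unit ball is $\{\rho\le1\}$. By dominated convergence, $\sigma(x)=\int\Phi'(t,0)|x(t)|\,d\mu$, where $\Phi'(t,0)$ is the right derivative at $s=0$.

\begin{theorem}\label{MO}
Suppose that $\Phi(t,\cdot)$ is strictly convex for almost every $t$ in the nonatomic part $\Omega_c$ of $\Omega$. The following are equivalent:
\begin{itemize}
\item[1)] $L^\Phi$ has the FPP.
\item[2)] $L^\Phi$ contains no asymptotically isometric copy of $\ell_1$.
\item[3)] There is no normalized disjointly supported sequence $(v_k)$ with $\sigma(v_k)\to1$.
\end{itemize}
In particular, $L^\Phi$ has the FPP if $\Phi'(t,0)=0$ almost everywhere.
\end{theorem}

\begin{proof}
That 1) implies 2) was recalled in Section 2. A sequence as in 3) satisfies $\sum|t_k|\sigma(v_k)=\sigma(\sum t_kv_k)\le\|\sum t_kv_k\|$, so 2) implies 3).

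Assume 3). Take a finite measure $\nu\le\mu$ equivalent to $\mu$, and let $g(x)=\int\min\{1,|x|\}\,d\nu$. The doubling condition gives (M1). Norm-null sequences have subsequences tending to $0$ almost everywhere, so $g$ is admissible. If $\bu\in\cN$ and $x\in L^\Phi$, then $\||u_n|\wedge|x|\|\to0$ by dominated convergence. Put $A_n=\{|u_n|>|x|\}$. Both $x1_{A_n}$ and $u_n1_{\Omega\setminus A_n}$ tend to $0$ in norm, so
$$
\rho(x+u_n)=\rho(x1_{\Omega\setminus A_n})+\rho(u_n1_{A_n})+o(1)=\rho(x)+\rho(u_n)+o(1).
$$
This is (M2). By Lemma \ref{modular}, it remains to check (1) and (3) of Theorem \ref{main}.

Bounded subsets of $L^\Phi$ are bounded in $\nu$-measure, because
$$
\nu\{|x|>s\}\le\nu\{t:\Phi(t,s)\le c\}+\rho(x)/c\qquad(s,c>0).
$$
Assume \eqref{R} with $R>0$, and take $a_k,b_k$ from Lemma \ref{mid}. The nonnegative integrands in \eqref{defect} tend to $0$ in $\nu$-measure. Fix $s,\epsilon>0$. On $\Omega_c\cap\{|a_k|,|b_k|\le s,\ |a_k-b_k|\ge\epsilon\}$, strict convexity bounds these integrands below by a strictly positive measurable function independent of $k$. Hence $a_k-b_k\to0$ in $\nu$-measure on $\Omega_c$, so $\bz$ is Cauchy in measure there. It is also bounded on each of the countably many atoms. Thus a subsequence converges almost everywhere, and the limit lies in $L^\Phi$ by Fatou's lemma. This proves (1).

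If (3) fails, Lemma \ref{modular} and the inequality $\sigma\le\rho$ give $\bu\in\cN$ with $\sigma(u_n)\to1/2$ and $\rho(u_n)\to1/2$. Pass to a subsequence with $\||u_i|\wedge|u_j|\|\le4^{-j}$ for $i<j$. Let $u_j'$ be the restriction of $u_j$ to $\{|u_j|>|u_i|\text{ for all }i\ne j\}$. These functions are disjointly supported, and
$$
\|u_j-u_j'\|\le\sum_{i\ne j}\||u_i|\wedge|u_j|\|\to0 .
$$
Then $v_k=u_{2k}'+u_{2k+1}'$ satisfies $\sigma(v_k)\to1$ and $\rho(v_k)\to1$, whence $\|v_k\|\to1$. After normalization this contradicts 3).
\end{proof}

\subsection{Preduals of von Neumann algebras}

We refer to \cite[Chapter III]{Ta} for the standard facts used here. Let $M$ be a $\sigma$-finite von Neumann algebra with unit ball $B_M$, and let $\varphi$ be a faithful normal state. Denote the norm of $M_*$ by $\|\cdot\|_1$. The quadratic form
$$
q(a)=\varphi(a^*a+aa^*)
$$
is weak$^*$ lower semicontinuous, and $q^{1/2}$ induces the $\sigma$-strong$^*$ topology on $B_M$. For $x\in M_*$, write $x(e\cdot f)$ for the functional $a\mapsto x(eaf)$. Define
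$$
g(x)=\inf\{\varphi(e)+\varphi(f)+\|x-x(e\cdot f)\|_1:\ e,f\in M\text{ projections}\}\le\|x\|_1 .
$$
Let $\cN$ consist of the bounded sequences with $g(u_n)\to0$. For $M=L_\infty[0,1]$, these are the bounded sequences that tend to $0$ in measure.

\begin{lemma}\label{proj}
(a) If $\bu,\bv\in\cN$, there are projections $p_n$ with $\varphi(p_n)\to0$ such that $\|u_n-u_n(p_n\cdot p_n)\|_1\to0$ and $\|v_n-v_n(p_n\cdot p_n)\|_1\to0$. In particular, $\cN$ is a linear space.

(b) If $\bz$ is bounded and $g(z_i-z_j)\to0$ as $i,j\to\infty$, then $\bz$ has an $\cN$-convergent subsequence.
\end{lemma}

\begin{proof}
(a) Let $b_n$ be the sum of four projections that realize $g(u_n)$ and $g(v_n)$ up to $1/n$. Put $\delta_n=\varphi(b_n)^{1/2}+1/n\to0$ and $p_n=1_{[\delta_n,\infty)}(b_n)$. Then $\varphi(p_n)\le\delta_n$. Each of the four projections, say $e$, satisfies
$$
\|e(1-p_n)\|^2\le\|(1-p_n)b_n(1-p_n)\|\le\delta_n .
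$$
So if $e,f$ are those chosen for $u_n$,
$$
\|u_n-u_n(p_n\cdot p_n)\|_1\le2\|u_n-u_n(e\cdot f)\|_1+2\delta_n^{1/2}\|u_n\|_1\to0 .
$$
The same argument applies to $v_n$.

(b) Passing to a subsequence, we may assume that for $v_j=z_{j+1}-z_j$ there are projections $e_j,f_j$ with $\varphi(e_j+f_j)+\|v_j-v_j(e_j\cdot f_j)\|_1<8^{-j}$. Put $h_{k,N}=\sum_{j=k}^N4^j(e_j+f_j)$, and let $c_k$ be the strong limit of the decreasing sequence $((1+h_{k,N})^{-1})_N$. For $h\ge0$ we have $1-(1+h)^{-1}\le h$ and $(1+h)^{-1}h(1+h)^{-1}\le1$. Therefore
$$
\varphi(1-c_k)\le2^{1-k},\qquad \|e_jc_k\|\le2^{-j},\qquad\|c_kf_j\|\le2^{-j}\qquad(j\ge k).
$$
Thus $\sum_j\|v_j(c_k\cdot1)\|_1$ and $\sum_j\|v_j(1\cdot c_k)\|_1$ are finite, so $z_j(c_k\cdot1)$ and $z_j(1\cdot c_k)$ converge in norm as $j\to\infty$.

Let $p_k=1_{[0,1/2]}(c_k)$. Then $\varphi(p_k)\le2^{2-k}$, and $1-p_k=c_kd_k=d_kc_k$ for some $d_k\in M$. Hence
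$$
z_j-z_j(p_k\cdot p_k)=z_j((1-p_k)\cdot1)+z_j(p_k\cdot(1-p_k))
$$
converges in norm as $j\to\infty$. Let $\zeta\in M^*$ be a weak$^*$ cluster point of $\bz$, and let $z$ be its normal part. The limit above is normal and equals $\zeta-\zeta(p_k\cdot p_k)$. The decomposition into normal and singular parts commutes with multiplication by elements of $M$, so this limit is $z-z(p_k\cdot p_k)$. Consequently $\limsup_jg(z_j-z)\le2\varphi(p_k)$ for every $k$.
\end{proof}

We build the modular from Moreau-type regularizations of the norm. For $t>0$ let
$$
\rho_t(x)=\max_{a\in B_M}\big(\re x(a)-tq(a)\big).
$$
The maximum exists by weak$^*$ compactness; let $a_t(x)$ attain it. The function $\rho_t$ is convex, $1$-Lipschitz and invariant under unimodular scalars, and $\max\{0,\|x\|_1-2t\}\le\rho_t(x)\le\|x\|_1$. Define $J(a)\in M_*$ by $J(a)(b)=\varphi(a^*b+ba^*)$. The map $J$ is additive, and $\|J(a)\|_1\le(2q(a))^{1/2}$ by the Cauchy--Schwarz inequality. Put
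$$
x^{t}=x-2tJ(a_t(x)).
$$

\begin{lemma}\label{moreau}
Let $x\in M_*$, $t>0$ and $a=a_t(x)$. Then:
\begin{itemize}
\item[(a)] $\re x(c)-tq(c)\le\rho_t(x)-tq(c-a)$ for all $c\in B_M$.
\item[(b)] $\rho_t(x)=\|x^t\|_1+tq(a)$, and $g(x^t)\le q(a)\le\|x\|_1/t$.
\item[(c)] $\rho_t(\lambda x)/\lambda\to0$ as $\lambda\to0^+$.
\item[(d)] $\rho_t(x+u_n)-\|u_n\|_1\to\rho_t(x)$ for every $\bu\in\cN$.
\end{itemize}
\end{lemma}

\begin{proof}
Expanding $q$ gives
$$
\re x(c)-tq(c)=\rho_t(x)+\re x^t(c-a)-tq(c-a).
$$
Replace $c$ by $a+s(c-a)$ and let $s\to0^+$. Maximality yields $\re x^t(c-a)\le0$ for all $c\in B_M$. This proves (a) and shows that $x^t(a)=\|x^t\|_1$. Since $J(a)(a)=q(a)$, the equality in (b) follows, and so does $q(a)\le\|x\|_1/t$.

By polar decomposition, $x^t=\langle\pi(\cdot)\xi,\eta\rangle$ for a normal representation $\pi$ and vectors with $\|\xi\|^2=\|\eta\|^2=\|x^t\|_1$. The equality $x^t(a)=\|x^t\|_1$ forces $\pi(a)\xi=\eta$ and $\pi(a^*)\eta=\xi$. Hence $x^t=x^t(e\cdot f)$ for $e=1_{\{1\}}(aa^*)$ and $f=1_{\{1\}}(a^*a)$. As $\varphi(e)+\varphi(f)\le q(a)$, (b) is proved.

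By (b), $q(a_t(\lambda x))\to0$ as $\lambda\to0^+$. Thus $0\le\rho_t(\lambda x)/\lambda\le\re x(a_t(\lambda x))\to0$, which is (c).

For (d), note first that $\rho_t(x+u_n)\le\rho_t(x)+\|u_n\|_1$. By Lemma \ref{proj}(a), we may assume that $u_n=u_n(p_n\cdot p_n)$ with $\varphi(p_n)\to0$. Take contractions $c_n\in p_nMp_n$ with $u_n(c_n)=\|u_n\|_1$. The contractions $b_n=(1-p_n)a(1-p_n)+c_n$ converge to $a$ in the $\sigma$-strong$^*$ topology, and $u_n(b_n)=\|u_n\|_1$. Therefore
$$
\rho_t(x+u_n)-\|u_n\|_1\ge\re x(b_n)-tq(b_n)\to\rho_t(x),
$$
which completes the proof.
\end{proof}

\begin{theorem}\label{vN}
The predual of a von Neumann algebra $M$ has an equivalent norm with the FPP if and only if $M$ is $\sigma$-finite. In that case, given $\epsilon>0$, the norm can be chosen so that $\|x\|\le\|x\|_1\le(1+\epsilon)\|x\|$.
\end{theorem}

\begin{proof}
If $M$ is not $\sigma$-finite, it has uncountably many normal states with orthogonal supports. They span $\ell_1(\Gamma)$ with $\Gamma$ uncountable, and no equivalent norm on that space has the FPP \cite{DLT}.

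Let $M$ be $\sigma$-finite and put $\rho=\sum_{l\ge1}2^{-l}\rho_{l\epsilon/4}$. Then $\|x\|_1-\epsilon\le\rho(x)\le\|x\|_1$, so $\{\rho\le1\}$ is the unit ball of a complex norm with the stated bounds. Lemma \ref{moreau}(b) and the estimate $\|x\|_1\le\|x^t\|_1+2t(2q(a_t(x)))^{1/2}$ give (M1). Lemma \ref{moreau}(d), applied to $x$ and to $0$, gives $\rho_t(x+u_n)-\rho_t(u_n)\to\rho_t(x)$. Dominated convergence in $l$ now yields (M2). In the same way, Lemma \ref{moreau}(c) yields $\sigma=0$. By Lemma \ref{modular} and Theorem \ref{main}, it suffices to prove $\cN$-rotundity.

Assume \eqref{R} with $R>0$, and denote the vectors of Lemma \ref{mid} by $v_k,w_k$. Fix $t=l\epsilon/4$. Since all the summands of $\rho$ are convex, \eqref{defect} holds for $\rho_t$. Let $c_k=a_t((v_k+w_k)/2)$. Adding the inequalities of Lemma \ref{moreau}(a) for $v_k$ and $w_k$ gives
$$
tq(c_k-a_t(v_k))+tq(c_k-a_t(w_k))\le\rho_t(v_k)+\rho_t(w_k)-2\rho_t\Big(\frac{v_k+w_k}2\Big)\to0 .
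$$
Hence $q(a_t(v_k)-a_t(w_k))\to0$, and so
$$
\|(v_k-w_k)-(v_k^t-w_k^t)\|_1\to0 .
$$
This remains true with $t=t_k$ if $t_k\to\infty$ slowly enough. By Lemma \ref{moreau}(b), both $(v_k^{t_k})$ and $(w_k^{t_k})$ belong to $\cN$. Therefore $(v_k-w_k)\in\cN$. The indices in Lemma \ref{mid} were arbitrary, so $g(z_i-z_j)\to0$ as $i,j\to\infty$. Lemma \ref{proj}(b) finishes the proof.
\end{proof}

\section{The FPP for renormings of separable dual spaces}

In the next two lemmas, $X$ has a boundedly complete Schauder basis with projections $P_k$. We write $Q_k=I-P_k$, with $Q_0=I$, and let $\cN$ be the scheme of bounded coordinatewise null sequences. By bounded completeness, every bounded sequence has an $\cN$-convergent subsequence. Consider the following property of a norm:
\begin{equation}\label{G}
\|Q_k\|\le1\text{ for all }k,\quad\text{and}\quad D(\bu)>r(\bu)\text{ for all }\bu\in\cN\text{ with }r(\bu)>0 .
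\end{equation}
The second condition is a coordinatewise form of the generalized Gossez--Lami Dozo property \cite{JM}. We first show that Lin's construction \cite{Lin1} applies to any such norm.

\begin{lemma}\label{lin}
Assume \eqref{G}, and let $0<\gamma_0<\gamma_1<\cdots$ tend to $1$. Then $X$ has the FPP for the equivalent norm $\ve x\ve=\sup_{k\ge0}\gamma_k\|Q_kx\|$.
\end{lemma}

\begin{proof}
If $\bw\in\cN$, then $Q_kw_n-w_n\to0$ for each $k$, so $\ve w_n\ve-\|w_n\|\to0$. Thus, for $\bu\in\cN$, the numbers $r(\bu)$ and $D(\bu)$ are the same for both norms.

Let $\bu\in\cN_1$ and $h\in X$. By \eqref{G}, $c=1-r(\bu)>0$. Choose $k$ with $\|Q_kh\|\le c/2$. Splitting the supremum at $k$, we have for every $w\in X$ and $\lambda>0$
$$
\ve w-\lambda h\ve\le\max\{\gamma_k(\|w\|+\lambda\|h\|),\ \|w\|+\lambda c/2\}.
$$
Take $w=u_n-(1-\lambda)u_m=(1-\lambda)(u_n-u_m)+\lambda u_n$, so that $\limsup_m\limsup_n\|w\|\le1-\lambda c$. In the new norm,
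$$
D(\bu,(1-\lambda)\bu+\lambda h)\le\max\{\gamma_k(1+\lambda\|h\|),\ 1-\lambda c/2\}.
$$
This is less than $1$ for small $\lambda$, and Theorem \ref{second} applies.
\end{proof}

To obtain \eqref{G}, we add up countably many convex functions, so that an asymptotic equality for the sum passes to each summand. We borrow this device from Odell and Schlumprecht \cite{OS}. Our summands come from concave envelopes adapted to the projections $Q_k$.

\begin{lemma}\label{strict}
The space $X$ has an equivalent norm satisfying \eqref{G}.
\end{lemma}

\begin{proof}
Start with an equivalent norm $|\cdot|$ for which the projection $P_A$ onto any interval $A$ of coordinates is contractive. By bounded completeness, its unit ball $B$ is compact and metrizable for coordinatewise convergence. For $\Psi\in C(B)$ and $x\in B$ put
$$
H_\Psi(x)=\sup\Big\{\sum_jt_j\Psi(x_j):\ x=\sum_jt_j\epsilon_jQ_{k_j}x_j\Big\}.
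$$
Here the sums are finite, $t_j\ge0$, $\sum t_j=1$, $\epsilon_j=\pm1$, $k_j\ge0$ and $x_j\in B$. The function $H_\Psi$ is even and concave, and
$$
|H_\Psi|\le\|\Psi\|_\infty,\qquad|H_\Psi-H_{\Psi'}|\le\|\Psi-\Psi'\|_\infty,\qquad H_\Psi(Q_kx)\ge H_\Psi(x).
$$
For a finite interval $A$, let $\psi_A(x)=|P_Ax|$. Each representation of $x$ as above satisfies $\psi_A(x)\le\sum t_j\psi_A(x_j)$. Hence
\begin{equation}\label{add}
H_{\Psi+\alpha\psi_A}\ge H_\Psi+\alpha\psi_A\qquad(\alpha\ge0).
\end{equation}

Let $(\Psi_i)$ be dense in $C(B)$, and define
$$
F(x)=2|x|+\sum_{i\ge1}2^{-i}\,\frac{H_{\Psi_i}(0)-H_{\Psi_i}(x)}{1+\|\Psi_i\|_\infty}\qquad(x\in B).
$$
Each summand is even, convex and nonnegative, vanishes at $0$, and does not increase under $Q_k$. Being bounded and convex, $F$ is Lipschitz on $\frac34B$. So $\{F\le1\}\subset\frac12B$ is the unit ball of an equivalent norm $\|\cdot\|$ with $\|Q_k\|\le1$, and $F(x)\to1$ as $\|x\|\to1$.

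Suppose that \eqref{G} fails for this norm. After scaling, passing to a subsequence and making a norm-null perturbation, we obtain a sequence $\bu$ supported on successive finite intervals $A_n$, with $\|u_n\|=1$ and $D(\bu)\le1$. For $m<n$ we have $u_n-u_m\in B$ and $u_n=Q_k(u_n-u_m)$ for a suitable $k$. In particular $\|u_n-u_m\|\ge1$. Taking all limits in $m$ and $n$ along a fixed free ultrafilter, we get
$$
\lim_m\lim_n\big(F(u_n-u_m)-F(u_n)\big)=0 .
$$
Each summand of $F$ contributes a nonnegative amount to this difference. Therefore
$$
\delta_m(\Psi):=\lim_n\big(H_\Psi(u_n)-H_\Psi(u_n-u_m)\big)
$$
satisfies $\lim_m\delta_m(\Psi_i)=0$ for every $i$. The functions $\delta_m$ are $2$-Lipschitz, so $\lim_m\delta_m=0$ uniformly on compact subsets of $C(B)$.

Put $\Lambda(\Psi)=\lim_nH_\Psi(u_n)$, $\psi_m=\psi_{A_m}$ and $c=\inf_m|u_m|>0$. By \eqref{add}, for $\alpha\ge0$,
\begin{equation}\label{step}
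\Lambda(\Psi+\alpha\psi_m)\ge\lim_nH_{\Psi+\alpha\psi_m}(u_n-u_m)\ge\Lambda(\Psi)-\delta_m(\Psi)+\alpha c .
\end{equation}
Choose $m_1<m_2<\cdots$ so that $\delta_{m_k}\le2^{-k-1}c$ on the compact set $\{\sum_{j<k}\alpha_j\psi_{m_j}:0\le\alpha_j\le1\}$. Starting from $\Lambda(0)=0$ and iterating \eqref{step}, we find that every convex combination $\Psi$ of the $\psi_{m_k}$ satisfies $\|\Psi\|_\infty\ge\Lambda(\Psi)\ge c/2$.

On the other hand, the sequence $(\psi_{m_k})$ is bounded and tends to $0$ at each point of $B$. It is therefore weakly null in $C(B)$. This contradicts Mazur's theorem.
\end{proof}

\begin{theorem}\label{dual}
Every Banach space isomorphic to a subspace of a separable dual space has an equivalent norm with the FPP.
\end{theorem}

\begin{proof}
By \cite{DFJP}, every separable dual space embeds isomorphically into a space with a boundedly complete basis. Lemmas \ref{strict} and \ref{lin} give the latter an equivalent norm with the FPP, and the FPP passes to closed subspaces.
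\end{proof}

\section{Consequences and further examples}

\textbf{1. An explicit norm on $L_1[0,1]$.}

\medskip

The function $\Phi(s)=s^2/(1+s)$ is doubling and strictly convex, with $\Phi'(0)=0$ and $s-1\le\Phi(s)\le s$. By Theorem \ref{MO}, the norm
$$
\|f\|=\inf\Big\{\alpha>0:\int_0^1\frac{|f(t)|^2}{\alpha(\alpha+|f(t)|)}\,dt\le1\Big\}
$$
has the FPP, and $\|f\|\le\|f\|_1\le2\|f\|$. The usual norm fails even the w-FPP \cite{Al}. This example shows that the FPP does not imply the Radon--Nikod\'ym property. Theorem \ref{vN} also covers the trace class on $\ell_2$ and every other separable predual of a von Neumann algebra, of any type.

\medskip

\textbf{2. Orlicz spaces with their Luxemburg norm.}

\medskip

Let $\Phi$ be any strictly convex doubling Orlicz function. Then $L^\Phi[0,1]$ has the FPP. Indeed, a normalized disjointly supported sequence satisfies $1=\rho(v_k)\ge\Phi(1)\|v_k\|_1-o(1)$. Thus $\limsup_k\sigma(v_k)\le\Phi'(0)/\Phi(1)<1$, and Theorem \ref{MO} applies. The choice $\Phi(s)=s\log(e+s)$ gives the nonreflexive space $L\log L$. For the Orlicz norm, by contrast, $L^\Phi[0,1]$ has the FPP only when it is reflexive \cite{DLT}.

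Taking $\Phi(t,s)=s^{p(t)}$ in Theorem \ref{MO} recovers the result of \cite{DJL} on variable Lebesgue spaces for bounded exponents with $p(t)>1$.

\medskip

\textbf{3. A nonreflexive space with the FPP and no copy of $\ell_1$.}

\medskip

Consider the James space \cite{Ja} with the norm
$$
\|x\|_J=\sup\Big(\sum_j\Big|\sum_{i\in A_j}x_i\Big|^2\Big)^{1/2},
$$
where the supremum runs over finite families of disjoint finite intervals. The unit vectors form a boundedly complete basis with $\|Q_k\|\le1$. Successive blocks satisfy $\|x+y\|_J^2\ge\|x\|_J^2+\|y\|_J^2$, so $D(\bu)\ge\sqrt2\,r(\bu)$ for $\bu\in\cN$. By Lemma \ref{lin}, the norm $\sup_k\gamma_k\|Q_kx\|_J$ has the FPP. This space is nonreflexive and has a separable dual, so it contains no copy of $\ell_1$.

Our results do not decide whether $c_0$ has an equivalent norm with the FPP.

\end{document}
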